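\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{enumerate}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\cost}{\mathcal{E}}
\newcommand{\ccs}{\mathcal{C}_\mathrm{c}^\infty}
\newcommand{\normord}[1]{{:}#1{:}}
\newcommand{\pos}{\mathsf{p}}
\newcommand{\bare}{\mathsf{q}}
\newcommand{\unit}{\mathbf{e}}
\newcommand{\hinf}{\underline{h}}
\newcommand{\di}{\mathrm{d}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
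\numberwithin{equation}{section}

\title{A quantum energy inequality for the $\phi^4$ model in $2+1$ dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For minimally coupled free fields, local averages of the energy density are bounded below independently of the state. Does this survive self-interaction in more than two spacetime dimensions? We show that it does in the $\phi^4$ model in $2+1$ dimensions, for any mass and any positive coupling. The bound holds for compactly supported averages at a sharp time, and it is uniform in the ultraviolet and volume cutoffs. It also covers nonminimal coupling. As a consequence, the energy density exists as a sesquilinear form in every limit of the cutoff theories, where it obeys linear energy bounds and a nontrivial state-independent quantum energy inequality.
\end{abstract}

\section{Introduction}\label{sec:intro}

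Positivity of the Hamiltonian $H$ of a quantum field theory is not inherited by its density $h$ \cite{EGJ}. The most one can expect is a \emph{quantum energy inequality} (QEI): for suitable sampling functions $f\geq 0$,
\begin{equation}\label{eq:qei0}
   (\psi,h(f)\psi)\geq -c_f\|\psi\|^2,
\end{equation}
with a constant $c_f$ that does not depend on the state $\psi$. Such bounds are well understood for free fields \cite{Fewster,Fliss}. With self-interaction, they have been obtained in conformal theories \cite{FewsterHollands}, the massive Ising model \cite{BCF} and the sine-Gordon model \cite{FroebCadamuro}, and at one-particle level in further integrable models \cite{BCM}. All of these examples are two-dimensional.

In higher dimensions, the available results on interacting theories are of a different kind. Inequalities from operator product expansions have state-dependent lower bounds \cite{BostelmannFewster}. The averaged null energy condition requires a complete null geodesic \cite{FLPW}. The quantum null and dominant energy conditions involve the entropy of the state \cite{CeyhanFaulkner,HLM}. The bounds of Fliss and Rolph \cite{FlissRolph} are integrated over all transverse directions and are state-independent only to leading order in a small parameter. To our knowledge, \eqref{eq:qei0} has not been established for compactly supported $f$ in any interacting model beyond two dimensions, and it is debated whether it should hold there \cite{Fliss,FFKP}. The question also bears on thermal states. Bostelmann, Cadamuro and Sangaletti \cite{BCS} derive noncommutative $L^4$ bounds for the Liouvillian density from \eqref{eq:qei0}, and they identify this input as the obstacle to treating self-interaction.

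In the present paper, we prove \eqref{eq:qei0} for the $\phi^4$ model in $2+1$ dimensions.

There are reasons to doubt such a result. State-independent bounds already fail for the nonminimally coupled free field \cite{FewsterOsterbrink}, and interacting fields in $2+1$ dimensions can sustain static negative energy densities \cite{OlumGraham}. Moreover, the energy density of our model contains divergent counterterms. That the \emph{total} renormalized Hamiltonian is bounded below is a deep theorem of Glimm and Jaffe \cite{GlimmJaffe}, and it relies on the kinetic energy being present everywhere. In $h(f)$ the kinetic energy is switched off together with the interaction, and any divergence involving derivatives of $f$ would destroy the bound. For spatial averages in $3+1$ dimensions, such a divergence does occur, even without interaction \cite{FHR}.

To see why a bound holds nevertheless, represent the state $\psi$ by the stationary diffusion process whose distribution at each time is $|\psi|^2$. This process can be written as $X+v$, where $X$ is the Euclidean free field and $v$ is a shift depending on the state. After completing a square, all divergences cancel and one finds, schematically,
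\begin{equation}\label{eq:heuristic}
   (\psi,h(f)\psi)=\int f\;\E\Big[\frac12\,\big|Dv+\lambda DY+3\lambda v\,DZ\big|^2+\frac\lambda4 v^4\Big]+\text{remainder}.
\end{equation}
Here $\lambda$ is the coupling, $D$ is the Euclidean gradient, and $Y,Z$ are explicit polynomials in $X$. The first term is positive and \emph{local}. It dominates the remainder, except for one contribution involving $\nabla f$, which is too singular by power counting. That contribution is tamed by a cancellation which holds because the drift of a quantum state is a gradient.

Our main claim is then as follows: \emph{In every state, the energy density averaged over a region of size $\tau$ is at least $-C(\tau^{-4}+\tau^{-1})$, with $C$ independent of all cutoffs.} This includes nonminimal coupling. In that case the interaction restores a bound that the free field lacks, as has been suggested for conformal theories \cite{FFKP}.

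Several ingredients come from earlier work. The diffusion process is that of Nelson \cite{Nelson}, and the corresponding variational principle for ground states is due to Holland \cite{Holland}. Renormalizing $\phi^4_3$ by completing a square in a control problem is the idea of Barashkov and Gubinelli \cite{BarashkovGubinelli}; their control is adapted to a scale parameter, while ours is adapted to Euclidean time. The combination $Dv+3\lambda vDZ$ is an infinitesimal form of the transformation of Jagannath and Perkowski \cite{JagannathPerkowski}. That the quartic term yields estimates independent of the surroundings is known from stochastic quantization \cite{MoinatWeber}. Large distances are handled by reflection positivity \cite{KLS,FILS}. For a recent construction of the global Hamiltonian on a torus, see \cite{BarashkovGunaratnam}. We assume no results of constructive field theory.

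The article is organized as follows. We define the model and state our bounds in Section~\ref{sec:model}. Section~\ref{sec:process} gives the precise form of \eqref{eq:heuristic}, and Section~\ref{sec:local} estimates the remainder. The QEI is proved in Section~\ref{sec:qei}, and the cutoffs are removed in Section~\ref{sec:limit}. We conclude in Section~\ref{sec:conclusions}. Appendix~\ref{app:gauss} contains the estimates on Gaussian polynomials.

\section{The energy density and its bounds}\label{sec:model}

We use the Hamiltonian lattice regularization, in which time remains continuous. Let $a\leq 2^{-7}$ and $L\geq 2^5$ be integer powers of 2, and set $\T=\R^2/L\Z^2$ and $\Lambda=a\Z^2/L\Z^2\subset\T$. For functions on $\Lambda$ we write $\int F=a^2\sum_xF(x)$ and $\langle F,G\rangle=\int FG$. Sums over the dual lattice are written $\int_p=L^{-2}\sum_p$. For $i=1,2$ let
\begin{equation}
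  \nabla_iF(x)=\frac{F(x+a\unit_i)-F(x)}{a},\qquad A_iF(x)=\frac{F(x+a\unit_i)+F(x)}{2}.
\end{equation}
Further, let $\Delta=-\sum_i\nabla_i^\ast\nabla_i$ and $\omega=(1-\Delta)^{1/2}$. In momentum space, $\nabla_i$ acts as $d_i(p)=(e^{iap_i}-1)/a$, and $\omega$ as $\omega_p=(1+|d(p)|^2)^{1/2}$. Derivatives in the continuum are denoted by $\partial$.

On $\Hil=L^2(\R^\Lambda)$, the field $\phi(x)$ acts by multiplication, and $\pi(x)=-i\,\delta/\delta\phi(x)$, where $\delta/\delta\phi(x)=a^{-2}\partial/\partial\phi(x)$. Operator inequalities are understood as sesquilinear forms on the Schwartz space $\Sch\subset\Hil$. The usual renormalization constants of the model are
\begin{equation}
   c=\int_p\frac1{2\omega_p},\qquad
   \gamma=\int_p\int_q\frac{1}{4\omega_p\omega_q\omega_{p+q}(\omega_p+\omega_q+\omega_{p+q})}.
\end{equation}
They diverge like $a^{-1}$ and $\log a^{-1}$, respectively. Colons denote Wick ordering with respect to the variance $c$. We fix a coupling $\lambda>0$, a finite mass shift $\mu\in\R$ and a curvature coupling $\xi\in\R$. For real functions $\chi,\theta$ we set
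\begin{equation}\label{eq:kdef}
\begin{aligned}
   k(\chi,\theta)&=\int\Big[\frac12\chi\,\pi^2+\frac12\sum_i(A_i\chi)(\nabla_i\phi)^2+\chi\,U(\phi)+\theta\,\normord{\phi^2}\Big],\\
   U(\phi)&=\frac12\phi^2+\frac\lambda4\normord{\phi^4}+3\lambda^2\gamma\,\normord{\phi^2}.
\end{aligned}
\end{equation}
The Schr\"odinger operator $k(1,\mu/2)$ has a strictly positive ground state $\Omega\in\Sch$, with eigenvalue $E_0L^2$, say. The renormalized energy density, smeared with a real $f\in\mathcal{C}^\infty(\T)$, and the Hamiltonian are
\begin{equation}\label{eq:hdef}
   h(f)=k(f,\theta_f)-E_0\int f,\quad \theta_f=\frac\mu2f-\xi(\partial_1^2+\partial_2^2)f;\qquad H=h(1).
\end{equation}
Thus $H\geq0$ and $H\Omega=0$.

Throughout, $C$ denotes constants that may depend on $\lambda,\mu,\xi$, but not on $a$, $L$ or the state. Dependence on test functions or on a small parameter is indicated by a subscript.

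\begin{definition}
A real function $g\in\mathcal{C}^\infty(\T)$ \emph{varies on the scale $\tau$} if $|\partial^\alpha g|\leq\tau^{-|\alpha|}$ for all $0\leq|\alpha|\leq6$. We write $\vol_\tau(g)$ for the area of the $\tau$-neighbourhood of $\supp g$.
\end{definition}

Every smooth real function is a multiple of one that varies on the scale 1. We can now state the main result.

\begin{theorem}\label{thm:qei}
Let $\tau\geq a$, and let $g$ vary on the scale $\tau$. Then
\begin{equation*}
   (\psi,h(g^4)\psi)\geq-C\,(\tau^{-4}+\tau^{-1})\vol_\tau(g)\,\|\psi\|^2\quad\text{for all }\psi\in\Sch.
\end{equation*}
\end{theorem}

The case $\tau\leq1$ is proved in Proposition~\ref{prop:short}, and the case $\tau\geq1$ in Proposition~\ref{prop:long}.

Since $\Sch$ is invariant under $e^{itH}$, spacetime averages follow by integration. For every real $g\in\ccs(\R\times\R^2)$ and large $L$,
\begin{equation}\label{eq:spacetime}
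   \int\di t\;e^{itH}h\big(g(t,\cdot)^4\big)e^{-itH}\geq-C_g.
\end{equation}
The fourth power takes the place of the square that is customary for free fields. It is suggested by the classical inequality $\frac\lambda4f\phi^4-\xi(\partial^2f)\phi^2\geq-\xi^2(\partial^2f)^2/(\lambda f)$, which also explains the term $\tau^{-4}$.

The QEI has the following counterpart from above, proved in Section~\ref{sec:limit}. It shows that $h(f)$ needs no further renormalization.

\begin{theorem}\label{thm:linear}
Let $f,j\in\ccs(\R^2)$ be real. For all $a$, all sufficiently large $L$ (depending only on the supports), and all unit vectors $\psi\in\Sch$,
\begin{equation*}
   |(\psi,h(f)\psi)|\leq C_f\,(\psi,(1+H)\psi),\qquad (\psi,\phi(j)\psi)^4\leq C_j\,(\psi,(1+H)\psi).
\end{equation*}
\end{theorem}

The second inequality is false for free fields, as coherent states show. It thus records that the interaction persists when the cutoffs are removed; compare \cite{HairerSteele}.

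\section{States as stationary processes}\label{sec:process}

\subsection{Admissible shifts}

Let $W(t,x)$, $t\in\R$, $x\in\Lambda$, be independent Wiener processes of variance $a^{-2}$ per unit time with respect to a filtration $(\mathcal{F}_t)$, and let
\begin{equation}
   X(t)=\int_{-\infty}^te^{-(t-s)\omega}\,\di W(s).
\end{equation}
At fixed $t$, the distribution of $X$ is $\Psi_0^2$, where $\Psi_0\propto\exp(-\frac12\langle\phi,\omega\phi\rangle)$ is the free ground state. In particular $\E X(x)^2=c$. Unless a time argument is shown, processes are evaluated at $t=0$.

\begin{definition}
An \emph{admissible shift} is an adapted, continuously differentiable process $v$ with values in $\R^\Lambda$, such that $(X,v)$ is stationary and $v,\dot v$ have moments of all orders. We then write $\phi=X+v$ and $b=\dot v-\omega X$, so that $\di\phi=b\,\di t+\di W$. The \emph{cost} $\cost(\chi,\theta)$ of $v$ is the expectation of \eqref{eq:kdef} with $\pi$ replaced by $b$.
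\end{definition}

We call a unit vector $\psi\in\Hil$ \emph{regular} if it is smooth, strictly positive, and proportional to $\Psi_0$ outside a compact set.

\begin{lemma}\label{lem:process}
\begin{enumerate}[(i)]
\item For each regular $\psi$ there is an admissible shift such that $\phi$ has distribution $\psi^2$ and $b=\delta\log\psi/\delta\phi$. It satisfies $\cost(\chi,\theta)=(\psi,k(\chi,\theta)\psi)$, and
\begin{equation}\label{eq:gradient}
   \E\langle b,K\phi\rangle=0\quad\text{for every real antisymmetric matrix }K.
\end{equation}
\item For each unit vector $\psi\in\Sch$ and each $f\geq0$ there are regular $\psi_n\to|\psi|$ with $(\psi_n,\phi(x)\psi_n)\to(\psi,\phi(x)\psi)$ and $\limsup_n(\psi_n,h(f)\psi_n)\leq(\psi,h(f)\psi)$.
\item Every admissible shift satisfies $E_0L^2\leq\cost(1,\mu/2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $\delta\log\psi/\delta\phi=-\omega\phi+u(\phi)$ with $u$ smooth and compactly supported. The diffusion with this drift has the invariant distribution $\psi^2$. For its stationary version, $v(t)=\int_{-\infty}^te^{-(t-s)\omega}u(\phi(s))\,\di s$ is admissible. Also $\|\pi(x)\psi\|^2=\E\,b(x)^2$, and integration by parts gives $\E\langle b,K\phi\rangle=-\frac12\tr K$.

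(ii) By density we may assume that $\psi$ has compact support. Then $\psi_\delta=((1-\delta)|\psi|^2+\delta\Psi_0^2)^{1/2}$ is regular, and the Cauchy--Schwarz inequality gives $|\pi(x)\psi_\delta|^2\leq(1-\delta)|\pi(x)\psi|^2+\delta|\pi(x)\Psi_0|^2$. Now let $\delta\to0$.

(iii) Write $H=\frac12\int\pi^2+\mathcal{V}(\phi)$ and $F=\log(\Omega+\delta)$. The function $F$ and its derivatives are bounded, and $H\Omega=0$ gives $\frac12\tr F''+\frac12\langle F',F'\rangle=\mathcal{V}\,\Omega/(\Omega+\delta)$. By It\^o's formula and stationarity,
\begin{equation*}
   0=\E\Big[\langle b,F'\rangle+\frac12\tr F''\Big]\leq\E\Big[\frac12\langle b,b\rangle+\frac{\Omega}{\Omega+\delta}\mathcal{V}\Big].
\end{equation*}
As $\delta\to0$, the right-hand side tends to $\cost(1,\mu/2)-E_0L^2$.
\end{proof}

\subsection{Completing the square}

We treat time and space together by setting $D_0=\partial_t$, $D_i=\nabla_i$ and $A_0=1$. For $\nu=0,1,2$ we then have the exact product rule
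\begin{equation}\label{eq:leibniz}
   D_\nu(FG)=A_\nu F\,D_\nu G+D_\nu F\,A_\nu G.
\end{equation}
For $n=2,3$ define
\begin{equation}\label{eq:trees}
   G_n(t)=\int_0^\infty e^{-s\omega}\,\E\big[\normord{X^n}(t+s)\,\big|\,\mathcal{F}_t\big]\,\di s,\qquad
   Y_n(t)=\int_0^\infty e^{-s\omega}G_n(t-s)\,\di s,
\end{equation}
and abbreviate $Z=Y_2$, $Y=Y_3$. These are adapted and translation invariant, and $Y_n$ lies in the $n$-th Wiener chaos. Explicitly, $G_n$ arises from $\normord{X^n}$ by inserting in momentum space the factor
\begin{equation}\label{eq:beta}
   \beta_n(p_1,\dots,p_n)=(\omega_{p_1+\dots+p_n}+\omega_{p_1}+\dots+\omega_{p_n})^{-1}.
\end{equation}

\begin{lemma}\label{lem:riesz}
For every admissible shift $F$ and every matrix $K$,
\begin{align}
   \E\langle\dot F,KX\rangle&=\E\langle F,K\omega X\rangle,\label{eq:riesz1}\\
   \E\langle\normord{X^n},F\rangle&=\sum_\nu\E\langle D_\nu Y_n,D_\nu F\rangle+\E\langle Y_n,F\rangle.\label{eq:riesz2}
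\end{align}
Further, the constants $\kappa_\nu=\E(D_\nu Z)^2$ satisfy $\sum_\nu\kappa_\nu+\E Z^2=\frac23\gamma$.
\end{lemma}
\begin{proof}
For $s\geq0$, stationarity and adaptedness give $\E\langle F(-s),KX\rangle=\E\langle F,Ke^{-s\omega}X\rangle$. Differentiation at $s=0$ yields \eqref{eq:riesz1}. For the same reasons,
\begin{equation*}
   \E\langle G_n,\dot F+\omega F\rangle=\int_0^\infty\E\big\langle\normord{X^n},e^{-s\omega}(\dot F+\omega F)(-s)\big\rangle\,\di s=\E\langle\normord{X^n},F\rangle.
\end{equation*}
On the left we insert $G_n=\dot Y_n+\omega Y_n$. The mixed terms add up to $\partial_t\E\langle Y_n,\omega F\rangle=0$, and \eqref{eq:riesz2} follows. Taking $n=2$ and $F=Z$, we find
\begin{equation*}
   \sum_\nu\kappa_\nu+\E Z^2=\E G_2^2=\int_p\int_q\frac{\beta_2(p,q)^2}{2\omega_p\omega_q}.
\end{equation*}
Symmetrization in $p,q,-p-q$ turns this into $\frac23\gamma$.
\end{proof}

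We introduce the renormalized products
\begin{equation}
   \Theta_\nu=(D_\nu Z)^2-\kappa_\nu,\qquad\Xi_\nu=D_\nu Y\,D_\nu Z-3\kappa_\nu X,
\end{equation}
and, given an admissible shift $v$,
\begin{equation}\label{eq:posdef}
   w=v+\lambda Y,\qquad l_\nu=D_\nu w+3\lambda\,A_\nu v\,D_\nu Z,\qquad
   \pos=\E\Big[\frac12\sum_\nu A_\nu^\ast(l_\nu^2)+\frac\lambda4v^4\Big].
\end{equation}
Note that $\pos$ is a nonnegative function on $\Lambda$ which does not depend on any sampling function. The precise form of \eqref{eq:heuristic} is the following.

\begin{proposition}\label{prop:identity}
There is a number $E_\ast$, depending only on $\lambda,a,L$, such that for every admissible shift,
\begin{equation}\label{eq:identity}
   \cost(\chi,\theta)=\int\chi\,(E_\ast+\pos)+T(\chi)+\sum_{m=1}^5\E\int I_m.
\end{equation}
Here $T(\chi)=-\sum_i\E\int\nabla_i\chi\,A_iv\,\nabla_iX$, and
\begin{align*}
   I_1&=\chi\big(\tfrac12v^2+\lambda Yv+\tfrac32\lambda Zv^2\big)+\big(\theta+\tfrac92\lambda^2\E[Z^2]\,\chi\big)(2Xw+v^2),\\
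   I_2&=\lambda\sum_i\nabla_i\chi\,\big(\nabla_iY\,A_iw+\tfrac32\nabla_iZ\,A_i(v^2)\big),\\
   I_3&=-\lambda^2\sum_\nu A_\nu\chi\,\big(3\,\Xi_\nu A_\nu w+\tfrac92\Theta_\nu(A_\nu v)^2\big),\\
   I_4&=\tfrac92\lambda^2\sum_i\kappa_i\big(2X(\chi w-A_i\chi\,A_iw)+\chi v^2-A_i\chi\,(A_iv)^2\big),\\
   I_5&=\lambda\chi\,\big(Xw^3-3\lambda XYw^2+3\lambda^2XY^2w\big).
\end{align*}
\end{proposition}
\begin{proof}
We insert $\phi=X+v$, $b=\dot v-\omega X$ and first consider the free part of the cost. The terms without $v$ give a multiple of $\int\chi$. Those quadratic in $v$ are $\frac12\sum_\nu A_\nu\chi(D_\nu v)^2+\frac12\chi v^2$. By \eqref{eq:riesz1} and \eqref{eq:leibniz}, the mixed terms are
\begin{equation*}
   \E\Big[-\langle\chi v,\omega^2X\rangle+\sum_i\langle A_i\chi\,\nabla_iv,\nabla_iX\rangle+\langle\chi v,X\rangle\Big]=T(\chi).
\end{equation*}
Up to terms of mean zero, $\normord{\phi^2}$ equals $2Xv+v^2$, and $\frac14\normord{\phi^4}$ equals $\normord{X^3}v+\frac32\normord{X^2}v^2+Xv^3+\frac14v^4$. We apply \eqref{eq:riesz2} with $F=\chi v$ and $F=\chi v^2$, and use \eqref{eq:leibniz}. This produces the terms containing $Yv$ and $Zv^2$ in $I_1$, and the terms in $I_2$. All terms containing $D_\nu v$ then combine to $A_\nu\chi$ times
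\begin{equation*}
\begin{aligned}
   \tfrac12(D_\nu v)^2+D_\nu v\,(\lambda D_\nu Y+3\lambda A_\nu v\,D_\nu Z)
   ={}&\tfrac12l_\nu^2-\tfrac12\lambda^2(D_\nu Y)^2-3\lambda^2\Xi_\nu A_\nu v-\tfrac92\lambda^2\Theta_\nu(A_\nu v)^2\\
   &-\tfrac92\lambda^2\kappa_\nu\big(2XA_\nu v+(A_\nu v)^2\big).
\end{aligned}
\end{equation*}
Since $3\lambda^2\gamma=\frac92\lambda^2(\sum_\nu\kappa_\nu+\E Z^2)$, the last line cancels against the mass counterterm, leaving $I_4$ and a contribution to $I_1$. Finally, we substitute $v=w-\lambda Y$ in the remaining terms that are linear in $v$ and contain $X$, $\nabla_iY$ or $\Xi_\nu$, and in $Xv^3$. Polynomials in $X,Y,Z$ and their derivatives have constant expectation. Hence they either vanish, by $\int\nabla_i\chi=0$ or by orthogonality of $X$ and $Y$, or they contribute to $E_\ast\int\chi$.
\end{proof}

\section{Local estimates}\label{sec:local}

We now show that the last two terms in \eqref{eq:identity} are small compared with $\pos$. Let $B_r(y)\subset\T$ denote the disc of radius $r$ around $y$.

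\begin{proposition}\label{prop:local}
Let $a\leq r\leq1$, and let $\chi,\theta$ be smooth and supported in $B_r(y)$, with $|\partial^\alpha\chi|\leq r^{-|\alpha|}$ for $|\alpha|\leq6$ and $|\partial^\alpha\theta|\leq r^{-2-|\alpha|}$ for $|\alpha|\leq1$. Set $B=\Lambda\cap B_{10r}(y)$. Then for every admissible shift and every $\epsilon>0$,
\begin{equation*}
   \sum_{m=1}^5\Big|\E\int I_m\Big|\leq\epsilon\int_B\pos+C_\epsilon r^{-2}.
\end{equation*}
If the shift satisfies \eqref{eq:gradient}, the same bound holds for $|T(\chi)|$.
\end{proposition}
\begin{proof}
Define an inverse length $M\geq r^{-1}\geq1$ by
\begin{equation}\label{eq:Mdef}
   M^4=r^{-4}+r^{-2}\int_B\pos.
\end{equation}
We show in Sections~\ref{sec:remainder} and \ref{sec:commutator} that each of the quantities in question, divided by $r^2$, is at most $CM^{15/4}r^{-1/4}$. By Young's inequality, this is at most $\epsilon M^4+C_\epsilon r^{-4}$.
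\end{proof}

\subsection{Norms and regularity}

In the following, a \emph{field} is a random function on $\Lambda$, and $\rho$ ranges over the lengths $a,2a,4a,\dots,1$. We write $\delta_\rho F(x)=F(x+\rho\unit_i)-F(x)$, where $i$ can take either value. Further, $P_\rho F(x)$ is the mean of $F$ over the lattice points in $x+[0,\rho)^2$; thus $P_a=1$.

Let $|\Phi|_q=\max_x(\E|\Phi(x)|^q)^{1/q}$. We say that a field $\Phi$ has \emph{order $\alpha$} if $|P_\rho\Phi|_q\leq C_q\rho^{-\alpha}$ for all $\rho$ and all $q<\infty$. The following facts are proved in Appendix~\ref{app:gauss}.

\begin{lemma}\label{lem:gauss}
\begin{enumerate}[(i)]
\item $X$, $D_\nu Y$, $\Xi_\nu$ and $XY$ have order $\frac{11}{20}$, while $D_\nu Z$ and $\Theta_\nu$ have order $\frac1{10}$.
\item $XY^2=\Upsilon+2Y\Gamma$, where $\Upsilon$ has order $\frac{11}{20}$ and $\Gamma$ has order $\frac1{10}$.
\item $|Y|_q+|Z|_q\leq C_q$, $|\delta_\rho Y|_q\leq C_q\rho^{1/2}$, $|\delta_\rho Z|_q\leq Cq\rho^{9/10}$, and $\kappa_\nu\leq Ca^{-1/10}$.
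\end{enumerate}
\end{lemma}

For fields $F$ supported in a fixed set of measure at most $Cr^2$, and for $0<s<1$, we define
\begin{equation}
   \|F\|_p=\Big(r^{-2}\,\E\int|F|^p\Big)^{1/p},\qquad\|F\|_{p,s}=\|F\|_p+\max_{\rho,i}\,(M\rho)^{-s}\|\delta_\rho F\|_p.
\end{equation}
Then $\|\delta_\rho F\|_p\leq2\min(1,M\rho)^s\|F\|_{p,s}$. Up to constants, these norms increase with $p$ and $s$, and they obey H\"older's inequality in $p$. Multiplication by $\chi$, $r\nabla_i\chi$, $r^2\Delta\chi$ or $r^2\theta$ is bounded on them, since these functions are bounded and have Lipschitz constant $C/r\leq CM$.

\begin{lemma}\label{lem:pairing}
If $\Phi$ has order $\alpha\in(0,s)$ and $1\leq q<p$, then
\begin{equation*}
   r^{-2}\big(\E|\langle\Phi,F\rangle|^q\big)^{1/q}\leq CM^\alpha\|F\|_{p,s},
\end{equation*}
where $C$ may depend on the exponents.
\end{lemma}
\begin{proof}
We have $P_{2\rho}=N_\rho P_\rho$, where $N_\rho$ averages over the translations by $0$, $\rho\unit_1$, $\rho\unit_2$ and $\rho(\unit_1+\unit_2)$. Hence
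\begin{equation*}
   \langle\Phi,F\rangle=\langle P_1\Phi,F\rangle+\sum_{\rho<1}\langle P_\rho\Phi,(1-N_\rho^\ast)F\rangle.
\end{equation*}
Now use H\"older's inequality, $\|(1-N_\rho^\ast)F\|_p\leq\max_i\|\delta_\rho F\|_p$, and $\sum_\rho\rho^{-\alpha}\min(1,M\rho)^s\leq CM^\alpha$.
\end{proof}

Choose a smooth $\eta$ with $0\leq\eta\leq1$ and $|\partial\eta|\leq C/r$, equal to 1 on $B_{3r}(y)$ and supported in $B_{4r}(y)$. Set $\tilde v=\eta v$ and $\tilde w=\eta w$.

\begin{lemma}\label{lem:regularity}
The norms $\|\tilde v\|_4$, $\|\tilde w\|_4$, $\|\tilde w\|_{2,9/10}$, $\|\tilde w\|_{12/5,3/5}$, $\|\tilde w\|_{3,3/10}$ and $\|\tilde v\|_{3,3/10}$ are all at most $CM$.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:gauss} gives $\|\eta Y\|_{p,3/10}\leq C_p$, so the first two bounds follow from \eqref{eq:Mdef}. Let $S=\|\tilde w\|_{2,9/10}$, which is finite. Interpolation between $L^2$ and $L^4$ gives
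\begin{equation}\label{eq:interpol}
   \|\tilde w\|_{12/5,3/5}\leq CS^{2/3}M^{1/3},\qquad\|\tilde w\|_{3,3/10}+\|\tilde v\|_{3,3/10}\leq C+CS^{1/3}M^{2/3}.
\end{equation}
It remains to bound $S$. From \eqref{eq:posdef} and $A_i\tilde v=A_i\eta\,A_iv+\frac14a^2\nabla_i\eta\nabla_iv$ we obtain
\begin{equation*}
   \nabla_i\tilde w=u_i-3\lambda A_i\tilde v\,\nabla_iZ,\qquad
   u_i=A_i\eta\;l_i+\nabla_i\eta\,\big(A_iw+\tfrac34\lambda\,(a\nabla_iv)(a\nabla_iZ)\big).
\end{equation*}
Here $\|u_i\|_2\leq CM^2$, because $|a\nabla_iZ|_4\leq C$. We sum this equation over the bonds from $x$ to $x+\rho\unit_i$, and write the sum of $aA_i\tilde v\,\nabla_iZ$ as $\tilde v(x)\delta_\rho Z(x)+J_\rho(x)$. Then $J_a=\frac12\delta_a\tilde v\,\delta_aZ$, and
\begin{equation*}
   J_{2\rho}(x)=J_\rho(x)+J_\rho(x+\rho\unit_i)+\delta_\rho\tilde v(x)\,\delta_\rho Z(x+\rho\unit_i).
\end{equation*}
For $M\rho\leq1$, iteration yields
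\begin{equation*}
   \|J_\rho\|_2\leq C\sum_{\rho'\leq\rho}\frac{\rho}{\rho'}\,\|\delta_{\rho'}\tilde v\|_3\,|\delta_{\rho'}Z|_6\leq C\rho^{9/10}\|\tilde v\|_{3,3/10},
\end{equation*}
and therefore $\|\delta_\rho\tilde w\|_2\leq CM^2\rho+C\rho^{9/10}\|\tilde v\|_{3,3/10}$. For $M\rho>1$ we use $\|\delta_\rho\tilde w\|_2\leq CM$. With \eqref{eq:interpol}, we arrive at $S\leq CM+CS^{1/3}M^{2/3}$, hence $S\leq CM$.
\end{proof}

\subsection{The remainder terms}\label{sec:remainder}

In all $I_m$, we may replace $v,w$ by $\tilde v,\tilde w$. Lemma~\ref{lem:regularity} and H\"older's inequality give
\begin{equation}\label{eq:products}
   \|\tilde v^2\|_{3/2,3/10}+\|\tilde w^2\|_{4/3,9/10}\leq CM^2,\quad
   \|\tilde w^3\|_{12/11,3/5}\leq CM^3,\quad
   \|\eta Y\tilde w\|_{2,3/10}\leq CM.
\end{equation}
The terms of $I_1$ without $X$ are bounded directly. To the other terms of $I_1$, $I_2$, $I_3$ and $I_5$ we apply Lemma~\ref{lem:pairing} with $q=1$, as follows:
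\begin{itemize}
\item the fields $X$, $\nabla_iY$, $\Xi_\nu$, $XY$, $\Upsilon$ of order $\frac{11}{20}$ are paired with $\tilde w$, $\tilde w^2$ or $\tilde w^3$, for which $s\geq\frac35$;
\item the fields $\nabla_iZ$, $\Theta_\nu$, $\Gamma$ of order $\frac1{10}$ are paired with $A_i(\tilde v^2)$, $(A_\nu\tilde v)^2$ or $\eta Y\tilde w$, for which $s=\frac3{10}$.
\end{itemize}
The resulting bounds on $r^{-2}|\E\int I_m|$ for $m=1,2,3,5$ are, respectively,
\begin{equation*}
   Cr^{-2}M^2,\qquad Cr^{-1}M^{21/10},\qquad CM^{21/10},\qquad CM^{71/20}.
\end{equation*}
The term $I_4$ is a lattice artefact. Since $a/r\leq\min(1,Ma)$, we have
\begin{equation*}
   \|\chi\tilde w-A_i\chi A_i\tilde w\|_2\leq CM\min(1,Ma)^{9/10},\qquad
   \|\chi\tilde v^2-A_i\chi(A_i\tilde v)^2\|_{3/2}\leq CM^2\min(1,Ma)^{3/10}.
\end{equation*}
With $\kappa_i\leq Ca^{-1/10}$ and $|X|_2\leq Ca^{-11/20}$, this gives $r^{-2}|\E\int I_4|\leq CM^{21/10}$. As $1\leq r^{-1}\leq M$, all five bounds are at most $CM^{15/4}r^{-1/4}$.

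\subsection{The term \texorpdfstring{$T(\chi)$}{T}}\label{sec:commutator}

The field $\nabla_iX$ has order $\frac32$, so Lemma~\ref{lem:pairing} does not apply to $T(\chi)$. We use \eqref{eq:gradient} instead. First, \eqref{eq:leibniz} gives
\begin{equation}\label{eq:T1}
   2T(\chi)=-\E\langle v,[\chi,\omega^2]X\rangle+\E\langle\Delta\chi,Xv\rangle.
\end{equation}
Next, we expand $0=\E\langle\dot v-\omega X,K(X+v)\rangle$ for antisymmetric $K$. By \eqref{eq:riesz1} and $\E\langle\omega X,KX\rangle=\frac12\tr K=0$, we obtain
\begin{equation}\label{eq:T2}
   2\E\langle v,K\omega X\rangle=-\E\langle\dot v,Kv\rangle.
\end{equation}
We will choose a localized $K$ such that $2K\omega$ agrees with $[\chi,\omega^2]$ to leading order.

Let $\vartheta$ be even, smooth and supported in $B_r(0)$, with $\vartheta(0)=1$ and $|\partial^\alpha\vartheta|\leq Cr^{-|\alpha|}$ for $|\alpha|\leq6$. We write $\chi(x)=\int_k\hat\chi_ke^{ikx}$, where $k$ now runs over $(2\pi/L)\Z^2$, and likewise for $\vartheta$. The bounds on the derivatives imply
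\begin{equation}\label{eq:fourier}
   \int_k|k|^n\big(|\hat\chi_k|+|\hat\vartheta_k|\big)\leq Cr^{-n}\qquad(n=0,1,2).
\end{equation}
Multiplying the convolution kernel of $\omega$ by $\vartheta$, we obtain a symmetric operator $\omega^r$ of range $r$, with symbol $\omega^r_p=\int_k\hat\vartheta_k\omega_{p+k}$. Set $\omega'=\omega-\omega^r$. Since $|\omega_{p+k}-\omega_p|\leq|k|$, we have $|\omega^r_{p+k}-\omega^r_p|\leq C|k|$ and $|\omega'_p|\leq C/r$. Moreover,
\begin{equation*}
   2\omega_p(\omega_{p+k}-\omega_p)=\omega_{p+k}^2-\omega_p^2-(\omega_{p+k}-\omega_p)^2,
\end{equation*}
and the part of this expression that is even in $k$ is at most $C|k|^2$ in modulus. Hence $|\omega_p\omega'_p|\leq Cr^{-2}$. Now define
\begin{equation}
   K=[\chi,\omega^r],\qquad R=[\chi,\omega^2]-2K\omega.
\end{equation}
The matrix $K$ is real and antisymmetric, with entries supported in $B_{2r}(y)\times B_{2r}(y)$, and $RX$ is supported in $B_{2r}(y)$. Both operators map $e^{ipx}$ to $\int_k\hat\chi_k\,m(k,p)\,e^{i(p+k)x}$, with
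\begin{equation*}
   m_K=\omega^r_p-\omega^r_{p+k},\qquad m_R=2\omega_p(\omega'_p-\omega'_{p+k})-(\omega_p-\omega_{p+k})^2.
\end{equation*}
Thus $|m_K|\leq C|k|$ and $|m_R|\leq C(|k|+r^{-1})^2$. By \eqref{eq:fourier}, the $\ell^2$ operator norms of $K$ and $[\delta_\rho,K]$ are at most $C/r$ and $C\rho/r^2$, so that
\begin{equation}\label{eq:Kbound}
   \|K\tilde w\|_{2,9/10}\leq CM/r.
\end{equation}
Further, $r^2RX$ has order $\frac12$, by \eqref{eq:fourier} and the estimate \eqref{eq:average} in the appendix.

In \eqref{eq:T1} and \eqref{eq:T2} we now substitute $v=w-\lambda Y$. The field $Y$ is orthogonal to $X$. By stationarity, $\E\langle\dot w,KY\rangle=\E\langle\dot Y,Kw\rangle$. Also $\E\langle\dot Y,KY\rangle=0$, since it is the trace of $[\chi,\omega^r]$ against a convolution operator, which commutes with $\omega^r$. Using $\dot w=l_0-3\lambda v\dot Z$, we arrive at
\begin{equation*}
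   2T(\chi)=-\E\langle\tilde w,RX\rangle+\E\langle\Delta\chi,X\tilde w\rangle+\E\big\langle\eta l_0-3\lambda\tilde v\dot Z-2\lambda\dot Y,\,K\tilde w\big\rangle.
\end{equation*}
We bound the term with $l_0$ by the Cauchy--Schwarz inequality and the others by Lemma~\ref{lem:pairing}, noting that $\|\tilde v\,K\tilde w\|_{6/5,3/10}\leq CM^2/r$. The result is
\begin{equation*}
   r^{-2}|T(\chi)|\leq Cr^{-2}M^{31/20}+Cr^{-1}\big(M^3+M^{21/10}+M^{31/20}\big)\leq CM^{15/4}r^{-1/4}.
\end{equation*}
This completes the proof of Proposition~\ref{prop:local}.

\section{The quantum energy inequality}\label{sec:qei}

\subsection{The vacuum energy}

The identity \eqref{eq:identity} involves $E_\ast$, whereas \eqref{eq:hdef} subtracts the true vacuum energy density $E_0$. We compare the two by constructing a shift for which $\pos$ is bounded.

\begin{proposition}\label{prop:vacuum}
It holds that $E_0\leq E_\ast+C$.
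\end{proposition}
\begin{proof}
Let $\rho_j=2^{-j}$, and let $\rho_n=a$. We set $Y^j=P_{\rho_j}Y$, $Z^j=P_{\rho_j}Z$, $y^j=Y^{j+1}-Y^j$ and $z^j=Z^{j+1}-Z^j$, and define recursively
\begin{equation}\label{eq:recursion}
   v^0=0,\qquad v^{j+1}=(1-3\lambda z^j)\,v^j-\lambda y^j.
\end{equation}
Then $v=v^n$ is an admissible, translation invariant shift.

By Lemma~\ref{lem:gauss}, $|z^j|_q\leq Cq\rho_j^{9/10}$ and $|y^j|_q\leq C_q\rho_j^{1/2}$. H\"older's inequality with exponents $2(j+1)^2q$ therefore shows that the products $\Pi=\prod_j(1+3\lambda|z^j|)$ and $\Pi_\nu=\prod_j(1+3\lambda|A_\nu z^j|)$ have all moments bounded uniformly in $n$. Solving \eqref{eq:recursion} and its derivative gives, pointwise,
\begin{equation*}
   |v^j|\leq\lambda\Pi\sum_{i<j}|y^i|,\qquad|D_\nu v^j|\leq\lambda\Pi_\nu\sum_{i<j}\big(3|A_\nu v^i|\,|D_\nu z^i|+|D_\nu y^i|\big).
\end{equation*}
Hence $|v^j|_q\leq C_q$, $|v^{j+1}-v^j|_q\leq C_q\rho_j^{1/2}$ and $|D_\nu v^j|_q\leq C_q\rho_j^{-11/20}$.

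Now let $l^j_\nu=D_\nu v^j+\lambda D_\nu Y^j+3\lambda A_\nu v^jD_\nu Z^j$, so that $l_\nu^n=l_\nu$ and $|l_\nu^0|_2\leq C$. From \eqref{eq:recursion} and \eqref{eq:leibniz},
\begin{equation*}
   l_\nu^{j+1}-l_\nu^j=-3\lambda\,D_\nu v^j\,A_\nu z^j+3\lambda\,A_\nu(v^{j+1}-v^j)\,D_\nu Z^{j+1}.
\end{equation*}
The norm $|\cdot|_2$ of this is at most $C\rho_j^{7/20}$, which is summable. Thus $\pos\leq C$.

Finally, fix a bump function $\chi\geq0$ supported in a unit disc, and let $\theta=\mu\chi/2$. By translation invariance, $T(\chi)=0$ and $\cost(\chi,\theta)=L^{-2}\cost(1,\mu/2)\int\chi$. Lemma~\ref{lem:process}(iii) and Propositions~\ref{prop:identity} and \ref{prop:local} now give $E_0\int\chi\leq E_\ast\int\chi+C$.
\end{proof}

\subsection{Short distances}

The error in Proposition~\ref{prop:local} involves $\pos$ on a larger disc than the support of $\chi$. To absorb it, we use discs that shrink towards the zeros of the sampling function.

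\begin{proposition}\label{prop:short}
Let $g$ vary on a scale $\tau\in[a,1]$. Then for all unit vectors $\psi\in\Sch$,
\begin{equation*}
   (\psi,h(g^4)\psi)\geq C^{-1}\int g^4\,(\psi,\phi(\cdot)\psi)^4-C\tau^{-4}\vol_\tau(g).
\end{equation*}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:process}, we may take $\psi$ to be regular and work with its shift. Set $f=g^4$, $r(x)=\tau|g(x)|/100$ and $N=\tau^{-4}\vol_\tau(g)$. The function $r$ has Lipschitz constant less than $1/50$, so it differs from $r(y)$ by at most $r(y)/5$ on $B_{10r(y)}(y)$. Where $g=0$, both $f$ and $\theta_f$ vanish. Where $g\neq0$, we have
\begin{equation}\label{eq:weights}
   |\partial^\alpha f|\leq Cfr^{-|\alpha|}\;\;(|\alpha|\leq6),\qquad|\partial^\alpha\theta_f|\leq Cfr^{-2-|\alpha|}\;\;(|\alpha|\leq1),\qquad fr^{-4}=C\tau^{-4}.
\end{equation}
In particular, the integral of $fr^{-4}$ over $\{g\neq0\}$ is at most $CN$, both on $\T$ and on $\Lambda$.

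Fix $0\leq\zeta\in\ccs(B_1(0))$, equal to 1 on $B_{1/2}(0)$. For $g(y)\neq0$, let $\zeta_y(x)$ be $r(y)^{-2}\zeta((x-y)/r(y))$ divided by the integral of this expression over $y$. As a function of $x$, that integral is bounded above and below on $\{g\neq0\}$, and its derivatives are at most $Cr^{-|\alpha|}$. Hence $\int\zeta_y\,\di^2y=1$ on $\{g\neq0\}$, and $|\partial^\alpha\zeta_y|\leq Cr(y)^{-2-|\alpha|}$. We separate the bulk from a boundary layer by means of
\begin{equation*}
   \sigma=\int_{0<r(y)<a}\zeta_y\,\di^2y,\qquad\Lambda_0=\{x\in\Lambda:r(x)\geq a/2\}.
\end{equation*}

\emph{The bulk.} If $r(y)\geq a$, then by \eqref{eq:weights} the pair $(\zeta_yf,\zeta_y\theta_f)$ is $Cf(y)r(y)^{-2}$ times a pair as in Proposition~\ref{prop:local}, with radius $r(y)$ and $B\subset\Lambda_0$. We integrate the resulting inequality over $y$. A point $x$ lies in $B$ only for $y$ in a set of area $Cr(x)^2$, on which $f$ and $r$ are comparable to their values at $x$. Using also Propositions~\ref{prop:identity} and \ref{prop:vacuum}, we obtain
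\begin{equation}\label{eq:bulk}
   \cost\big((1-\sigma)f,(1-\sigma)\theta_f\big)\geq\int(1-\sigma)f\,(E_0+\pos)-C\epsilon\int_{\Lambda_0}f\pos-C_\epsilon N.
\end{equation}

\emph{The boundary layer.} Where $\sigma\neq0$, we have $r\leq2a$, and crude bounds suffice. Indeed $c+\gamma\leq C/a$, and $E_0\leq Ca^{-3}$ by the trial vector $\Psi_0$. With \eqref{eq:weights}, it follows that $f\,(U(\phi)-E_0)+\theta_f\normord{\phi^2}\geq f\,(\frac\lambda8\phi^4-Cr^{-4})$ at these points. Therefore
\begin{equation}\label{eq:layer}
   \cost(\sigma f,\sigma\theta_f)\geq\int\sigma f\,(E_0+\bare)-CN,\qquad
   \bare=\E\Big[\frac12b^2+\frac12\sum_iA_i^\ast\big((\nabla_i\phi)^2\big)+\frac\lambda8\phi^4\Big].
\end{equation}

\emph{Absorbing the error.} Let $\mathcal{Q}=\int(1-\sigma)f\pos+\int\sigma f\bare$. We have $v=\phi-X$, $\dot v=b+\omega X$ and $\E(\omega X)^2+\E(\nabla_iX)^2\leq Ca^{-3}$. Together with Lemma~\ref{lem:gauss}, this gives
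\begin{equation*}
   \E v(x)^4\leq C\min\big(\pos(x),\bare(x)+a^{-3}\big),\qquad
   \pos(x)\leq C\Big(\bare(x)+a^{-3}+\sum_{|x'-x|\leq a}\E v(x')^4\Big).
\end{equation*}
The first inequality yields $\int f\,\E v^4\leq C(\mathcal{Q}+N)$. For $x\in\Lambda_0$ and $|x'-x|\leq a$ we have $f(x)\leq Cf(x')$, so the second one then yields $\int_{\Lambda_0}f\pos\leq C(\mathcal{Q}+N)$. Adding \eqref{eq:bulk} and \eqref{eq:layer} and choosing $\epsilon$ small, we conclude that
\begin{equation}\label{eq:coercive}
   (\psi,h(f)\psi)\geq\tfrac12\mathcal{Q}-CN\geq C^{-1}\int f\,\E v^4-CN.
\end{equation}
Since $(\psi,\phi(x)\psi)=\E v(x)$, the claim follows by Jensen's inequality.
\end{proof}

\subsection{Long distances}

For $\tau>1$, Proposition~\ref{prop:short} gives a lower bound proportional to the area. We improve it by the chessboard method \cite{FILS}, in the ground state version of \cite{KLS}. Let $\hinf(f)$ denote the infimum of $(\psi,h(f)\psi)$ over unit vectors $\psi\in\Sch$.

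Cut $\T$ into squares $Q$ of side $\ell\leq L/2$, where $\ell\geq1$ is a power of 2, along lines that bisect lattice bonds. We call $f$ \emph{flat} if, within distance $1/4$ of each line, it does not depend on the normal coordinate. Each line, together with the opposite one, divides $\T$ into two halves. We denote by $f_\pm$ the reflection symmetric functions that agree with $f$ on one of the halves. Further, $f^Q$ is the function that agrees with $f$ on $Q$ and is symmetric under all these reflections.

\begin{lemma}\label{lem:chess}
Let $f\geq0$ be flat. Suppose that $\hinf$ is finite on the finite set $\mathfrak{F}$ of functions obtained from $f$ by iterating the maps $f\mapsto f_\pm$ for arbitrary lines. Then
\begin{equation*}
   \hinf(f)\geq(\ell/L)^2\sum_Q\hinf(f^Q).
\end{equation*}
\end{lemma}
\begin{proof}
Identifying the two halves by reflection, we can write
\begin{equation*}
   h(f)=h_+\otimes1+1\otimes h_--\sum_xf(x)\,\phi(x)\otimes\phi(x),
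\end{equation*}
with real operators $h_\pm$, where the sum runs over the bonds that are cut. By flatness, $h(f_\pm)$ has the same form with $h_\pm$ on both sides. To compute $\hinf(f)$, it suffices to consider vectors with a finite Schmidt decomposition $\psi=\sum_ns_n\,\alpha_n^+\otimes\alpha_n^-$, where $s_n\geq0$ and the $\alpha^\pm_n$ are real Schwartz functions. Let $\psi_\pm=\sum_ns_n\,\alpha^\pm_n\otimes\alpha^\pm_n$. Applying $2uu'\leq u^2+u'^2$ to the matrix elements $(\alpha_n^\pm,\phi(x)\alpha^\pm_m)$ gives $2(\psi,h(f)\psi)\geq\sum_\pm(\psi_\pm,h(f_\pm)\psi_\pm)$. Hence $2\hinf(f)\geq\hinf(f_+)+\hinf(f_-)$, and likewise on all of $\mathfrak{F}$.

The function $\Phi(f')=\hinf(f')-(\ell/L)^2\sum_Q\hinf(f'^{Q})$ on $\mathfrak{F}$ obeys the same inequality. So if $f'$ minimizes $\Phi$, then so do $f'_\pm$. By repeatedly doubling one square, we reach a minimizer that is symmetric under all reflections, and there $\Phi$ vanishes. Thus $\Phi\geq0$.
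\end{proof}

\begin{proposition}\label{prop:long}
If $g$ varies on a scale $\tau\geq1$, then $h(g^4)\geq-C\tau^{-1}\vol_\tau(g)$.
\end{proposition}
\begin{proof}
We take $\ell=1$ and let $z$ range over the corners of the squares. Choose an even function $\zeta\geq0$ on $\R$, supported in $[-\frac34,\frac34]$, such that $\zeta^{1/4}$ is smooth and $\sum_{n\in\Z}\zeta(\cdot-n)=1$. Set $\zeta_z(x)=\zeta(x_1-z_1)\zeta(x_2-z_2)$, and $\chi_A=\sum_{z\in A}\zeta_z$ for any set $A$ of corners.

The functions $\chi_A$ are flat, and their reflections are of the same form. Proposition~\ref{prop:short} gives $h(\zeta_z)\geq-C$, hence $\hinf(\chi_A)\geq-CL^2$. If all or none of the corners of $Q$ lie in $A$, then $\chi_A^Q$ equals 1 or 0, and $\hinf(\chi_A^Q)=0$. By Lemma~\ref{lem:chess},
\begin{equation}\label{eq:perimeter}
   h(\chi_A)\geq-C\,\#\{Q:\text{some but not all corners of $Q$ lie in }A\}.
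\end{equation}

Now let $f=g^4$ and $f_z=\max(0,f(z)-7/\tau)$. We decompose
\begin{equation*}
   f=\int_0^\infty\chi_{\{z:f_z>s\}}\,\di s+\sum_z(f-f_z)\zeta_z.
\end{equation*}
By \eqref{eq:perimeter}, the integral contributes at least $-C$ times the sum over $Q$ of the oscillation of $f_z$ on the corners of $Q$. This sum is at most $C\tau^{-1}\vol_1(g)$.

On $\supp\zeta_z$ we have $|f-f(z)|\leq6/\tau$. If $f_z>0$, then $1\leq\tau(f-f_z)\leq13$ there; if $f_z=0$, then $\tau g^4\leq13$ there. In both cases, $\tau(f-f_z)\zeta_z$ is the fourth power of a function whose derivatives up to order six are bounded by $C$. Thus $h((f-f_z)\zeta_z)\geq-C/\tau$ by Proposition~\ref{prop:short}. At most $C\vol_1(g)$ of these terms are nonzero, and $\vol_1(g)\leq\vol_\tau(g)$.
\end{proof}

This completes the proof of Theorem~\ref{thm:qei}.

\section{Removal of the cutoffs}\label{sec:limit}

We first derive the linear energy bound from the QEI.

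\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Choose $\ell$ so that $\supp f$ lies in one square $Q$, at distance at least 1 from its boundary, and let $L\geq2\ell$. Choose $\epsilon>0$ so that $\epsilon|\partial^\alpha f|\leq\frac12$ for $|\alpha|\leq6$. All reflections of $1\pm\epsilon f$ are then fourth powers of functions whose derivatives up to order six are bounded by $C$. By Proposition~\ref{prop:short}, $\hinf\geq-CL^2$ on them. All squares other than $Q$ contribute $\hinf(1)=0$ in Lemma~\ref{lem:chess}. Hence $H\pm\epsilon h(f)\geq-C\ell^2$, which is the first claim.

For the second, take $g\in\ccs(\R^2)$ equal to 1 on $\supp j$, and combine H\"older's inequality, Proposition~\ref{prop:short} and the first claim.
\end{proof}

To show that the QEI remains nontrivial in the limit, we need states of large local energy. They are provided by the following estimate.

\begin{lemma}\label{lem:momentum}
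For real $j\in\ccs(\R^2)$, we have $\|\pi(j)\Omega\|\leq C_j$.
\end{lemma}
\begin{proof}
By linearity we may assume that $j$ is supported in a unit disc, to which we apply Section~\ref{sec:local} with $r=1$. For regular $\psi$ we have $\|\pi(j)\psi\|^2=\E\langle b,j\rangle^2$, and
\begin{equation*}
   \langle b,j\rangle=\langle l_0,j\rangle-\lambda\langle\dot Y,j\rangle-3\lambda\langle\dot Z,j\tilde v\rangle-\langle X,\omega j\rangle.
\end{equation*}
Lemmas~\ref{lem:pairing} (with $q=2$) and \ref{lem:regularity} give $\|\pi(j)\psi\|^2\leq C_jM^4=C_j(1+\int_B\pos)$. We average this over all lattice translates of $j$. For $g=1$ and $\tau=1$ we have $\sigma=0$, so \eqref{eq:coercive} reads $\int\pos\leq2(\psi,H\psi)+CL^2$. Hence the average is at most $C_j(1+L^{-2}(\psi,H\psi))$. Now let $\psi\to\Omega$ as in Lemma~\ref{lem:process}(ii), and use lower semicontinuity and the translation invariance of $\Omega$.
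\end{proof}

Consider any sequence of cutoffs with $a_n\to0$ and $L_n\to\infty$, and label the corresponding objects by $n$. We take limits along a free ultrafilter, which replaces the passage to subsequences. The bounded sequences $\psi_n\in\Hil_n$, modulo null sequences, form a Hilbert space. Let $\mathcal{D}$ be the subspace represented by sequences for which $\|H_n\psi_n\|$ is also bounded, and let $\Hil_\infty$ be its closure.

The resolvents $(1+H_n)^{-1}$ induce a positive contraction with range $\mathcal{D}$. On $\Hil_\infty$ it is injective, so it equals $(1+H_\infty)^{-1}$ for a selfadjoint operator $H_\infty\geq0$ with domain $\mathcal{D}$. The vacuum $\Omega_\infty=(\Omega_n)$ satisfies $H_\infty\Omega_\infty=0$. By spectral truncation, $\Hil_\infty$ contains every bounded sequence for which $(\psi_n,H_n\psi_n)$ is bounded. On the lattice,
\begin{equation}\label{eq:weyl}
   e^{-i\phi(j)}h(f)e^{i\phi(j)}=h(f)+\pi(fj)+\frac12\int fj^2.
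\end{equation}
For $f=1$ and $\pm j$, positivity of $H$ then gives $e^{-i\phi(j)}He^{i\phi(j)}\leq2H+\int j^2$. Hence the Weyl operators $e^{i\phi(j)}$ act unitarily on $\Hil_\infty$. Together with $e^{itH_\infty}$, they generate from $\Omega_\infty$ the vacuum sector of the limit theory, whose correlation functions are the limits of those on the lattice.

\begin{theorem}\label{thm:limit}
For real $f\in\ccs(\R^2)$, the formula
\begin{equation*}
   (\psi,h_\infty(f)\psi')=\lim_n\,(\psi_n,h_n(f)\psi'_n),
\end{equation*}
where $\|H_n\psi_n\|$ and $\|H_n\psi_n'\|$ are bounded, defines a hermitean form on $\mathcal{D}\times\mathcal{D}$. The field $\phi(j)$ is defined as a form in the same way. These forms satisfy the inequalities of Theorem~\ref{thm:qei}, for all $\tau>0$ and compactly supported $g$, and those of Theorem~\ref{thm:linear}. If $g\neq0$, then $h_\infty(g^4)$ is not bounded above, even on the vacuum sector.
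\end{theorem}
\begin{proof}
If $\psi_n\to0$ and $\|H_n\psi_n\|$ is bounded, then $(\psi_n,H_n\psi_n)\to0$. By Theorem~\ref{thm:linear}, the limits therefore exist and do not depend on the representatives. Since $(\psi,H_\infty\psi)=\lim_n(\psi_n,H_n\psi_n)$, all inequalities pass to the limit.

For the last statement, let $\psi_n=e^{is\phi(j)}\Omega_n$ with $s\in\R$. By \eqref{eq:weyl} and Lemma~\ref{lem:momentum}, $\|H_n\psi_n\|$ is bounded, so this sequence defines a unit vector $\psi\in\mathcal{D}$. As $\Omega_n$ is real, $(\Omega_n,\pi(x)\Omega_n)=0$. Thus \eqref{eq:weyl} gives
\begin{equation*}
   (\psi,h_\infty(g^4)\psi)=(\Omega_\infty,h_\infty(g^4)\Omega_\infty)+\frac{s^2}2\int g^4j^2\,\di^2x,
\end{equation*}
which is unbounded in $s$ if we choose $j=g$.
\end{proof}

In the terminology of \cite{BCS}, the form $h_\infty(g^4)$ thus fulfills a nontrivial quantum inequality with respect to the Hilbert space norm. The spacetime version \eqref{eq:spacetime} holds in the limit as well, by integration.

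\section{Conclusions}\label{sec:conclusions}

We have shown that a self-interacting field in more than two spacetime dimensions can obey a state-independent QEI. The model is neither conformal nor integrable, and the coupling need not be small. The proof replaces the sum of normal ordered squares, familiar from free fields, with a sum of squares of random fields, in which renormalization becomes an algebraic cancellation. The quartic term then controls large field values, which is why nonminimal coupling does no harm.

Our estimates hold along every sequence of lattice cutoffs. We have not addressed uniqueness or Lorentz covariance of the limit, nor its comparison with other regularizations. We do not claim that the powers of $\tau$ are optimal; for minimal coupling, dimensional analysis suggests $\tau^{-3}$ at short distances. Spatial averaging is essential in our argument, and we make no statement about averages along a single worldline.

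For thermal states, Theorem~\ref{thm:qei} supplies the input that the $L^4$ inequality of \cite{BCS} was lacking in this model. The other input is a bound on the thermal fluctuations of $h(f)$. Theorem~\ref{thm:linear} reduces it, in finite volume, to the second moment of $H$ in the Gibbs state, which we have not estimated uniformly in the cutoff. It would also be interesting to treat other components of the stress tensor, in particular the null energy, where the potential does not appear.

\appendix

\section{Estimates on Gaussian polynomials}\label{app:gauss}

We prove Lemma~\ref{lem:gauss}. The power counting is the usual one for $\phi^4_3$, cf.~\cite{BarashkovGubinelli,JagannathPerkowski}. On polynomials of degree $n$ in a Gaussian field, the $L^q$ norm is at most $(q-1)^{n/2}$ times the $L^2$ norm for $q\geq2$ \cite[Theorem~5.10]{Janson}. It therefore suffices to bound second moments. We fix $\epsilon=1/100$.

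\paragraph{Preliminaries.}
Uniformly in the cutoffs, $\omega_p$ is comparable to $1+\operatorname{dist}(p,\frac{2\pi}a\Z^2)$. Splitting the sum according to whether $\omega_q$ or $\omega_{p-q}$ is less than $\omega_p/2$, one finds the standard bound
\begin{equation}\label{eq:conv}
   \int_q\omega_q^{-\alpha}\omega_{p-q}^{-\beta}\leq C\omega_p^{2-\alpha-\beta}\qquad(\alpha,\beta<2<\alpha+\beta).
\end{equation}
The symbol of $P_\rho$ satisfies $|\hat P_\rho|\leq1$ and $\int_p|\hat P_\rho|^2=\rho^{-2}$. Splitting at $\omega_p=1/\rho$, we obtain
\begin{equation}\label{eq:average}
   \sup_k\int_p|\hat P_\rho(p+k)|^2\,\omega_p^{2\alpha-2}\leq C\rho^{-2\alpha}\qquad(0<\alpha\leq1).
\end{equation}
For a translation invariant field $\Phi$, define its \emph{density} $S_\Phi$ by $\E\,\Phi(x)\Phi(0)=\int_pe^{ipx}S_\Phi(p)$. By \eqref{eq:average}, a Gaussian polynomial with $S_\Phi\leq C\omega_p^{2\alpha-2}$ has order $\alpha$. In particular, a bound $C\omega_p^{-1+6\epsilon}$ implies order $\frac{11}{20}$, and $C\omega_p^{-2+4\epsilon}$ implies order $\frac1{10}$.

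Write $X(t,x)=\int_pe^{ipx}X_p(t)$, so that $\E X_p(t)X_q(s)=L^2\delta_{p+q,0}\,e^{-|t-s|\omega_p}/(2\omega_p)$. All fields in question are finite sums of expressions
\begin{equation*}
   \Phi(x)=\int_{p_1}\!\cdots\!\int_{p_n}e^{i(p_1+\dots+p_n)x}\int\mathsf{k}(p_1,\dots,p_n;\di s_1\cdots\di s_n)\;\normord{X_{p_1}(-s_1)\cdots X_{p_n}(-s_n)}
\end{equation*}
with complex measures $\mathsf{k}$. We call the total variation $|\mathsf{k}|(p_1,\dots,p_n)$ the \emph{kernel} of $\Phi$. Bounding the time correlations by 1, we have
\begin{equation}\label{eq:density}
   S_\Phi(p)\leq C\int_{p_1+\dots+p_n=p}|\mathsf{k}|^2\,\prod_j\omega_{p_j}^{-1}.
\end{equation}
By Wick's theorem, a product of two such fields is a sum over contractions. Each contracted pair of momenta $q,-q$ contributes $\int_q\omega_q^{-1}$ to the bound on the kernel. The density of the uncontracted term is at most $C$ times the convolution of the two densities.

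\paragraph{The fields $Y$ and $Z$.}
By \eqref{eq:trees}, $D_\nu Y_n$ has all times $s_j$ equal to one $s\geq0$, and $\mathsf{k}=\beta_n\,m_\nu(p;\di s)$. Here $p$ is the total momentum and
\begin{equation*}
   m_0(p;\di s)=\delta_0(\di s)-\omega_pe^{-s\omega_p}\di s,\qquad m_i(p;\di s)=d_i(p)\,e^{-s\omega_p}\di s.
\end{equation*}
So the kernel of $D_\nu Y_n$ is at most $2\beta_n$, and that of $Y_n$ is $\beta_n/\omega_p$. We have $\beta_2^2\leq\omega_p^{-1}(\omega_{p_1}\omega_{p_2})^{-1/2}$ and $\beta_3^2\leq(\omega_{p_1}\omega_{p_2}\omega_{p_3})^{-2/3}$. Therefore \eqref{eq:conv} gives
\begin{equation}\label{eq:N2}
   \int_{p_1+p_2=p}\frac{\beta_2^2}{\omega_{p_1}\omega_{p_2}}\leq C\omega_p^{-2},\qquad
   \int_{p_1+p_2+p_3=p}\frac{\beta_3^2}{\omega_{p_1}\omega_{p_2}\omega_{p_3}}\leq C\omega_p^{-1}.
\end{equation}
Thus the densities of $X$, $D_\nu Y$, $D_\nu Z$, $Y$, $Z$ are at most $C$ times $\omega_p^{-1}$, $\omega_p^{-1}$, $\omega_p^{-2}$, $\omega_p^{-3}$, $\omega_p^{-4}$, respectively. This gives the orders of the first three. It also gives part (iii) of the lemma, because $|e^{i\rho p_i}-1|\leq\min(2,\rho\,\omega_p)$.

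\paragraph{The field $\Theta_\nu$.}
The fully contracted term of $(D_\nu Z)^2$ is $\kappa_\nu$. The uncontracted term has density at most $C\omega_p^{-2+2\epsilon}$, by \eqref{eq:conv}. The term with one contraction has kernel at most
\begin{equation*}
   C\int_q\omega_q^{-1}(\omega_{p_1}+\omega_q)^{-1}(\omega_{p_2}+\omega_q)^{-1}\leq C(\omega_{p_1}\omega_{p_2})^{-1/2+\epsilon},
\end{equation*}
hence density at most $C\omega_p^{-2+4\epsilon}$.

\paragraph{The field $\Xi_\nu$.}
The uncontracted term of $D_\nu Y\,D_\nu Z$ has density at most $C\omega_p^{-1+\epsilon}$. The term with one contraction has kernel at most
\begin{equation*}
   C\int_q\omega_q^{-1}(\omega_{p_1}+\omega_q)^{-1}(\omega_{p_2}+\omega_{p_3}+\omega_q)^{-1}\leq C(\omega_{p_1}\omega_{p_2}\omega_{p_3})^{-1/3+\epsilon},
\end{equation*}
hence density at most $C\omega_p^{-1+6\epsilon}$. The term with two contractions is $3\int_pe^{ipx}\mathcal{K}_p$, where, with $q=q_1+q_2$,
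\begin{equation*}
   \mathcal{K}_p=\int_{q_1}\int_{q_2}\frac{\beta_2(q_1,q_2)\,\beta_3(-q_1,-q_2,p)}{2\omega_{q_1}\omega_{q_2}}\iint m_\nu(q;\di s)\,m_\nu(p-q;\di s')\,e^{-|s-s'|(\omega_{q_1}+\omega_{q_2})}X_p(-s').
\end{equation*}
The subtracted term $\kappa_\nu X_p(0)$ arises from $\mathcal{K}_p$ by three replacements: $\beta_3$ by $\beta_2$, then $m_\nu(p-q)$ by $m_\nu(-q)$, and $X_p(-s')$ by $X_p(0)$. We always have $\beta_3\leq\beta_2$. For $\omega_q\geq2\omega_p$ we have in addition
\begin{equation*}
   \beta_2-\beta_3\leq2\beta_2\,\frac{\omega_p}{\omega_q},\qquad
   \int|m_\nu(p-q)-m_\nu(-q)|\leq C\,\frac{\omega_p}{\omega_q},\qquad
   \int|m_\nu(-q;\di s')|\,\sqrt{s'}\leq C\omega_q^{-1/2},
\end{equation*}
while $\E|X_p(-s')-X_p(0)|^2\leq2s'\omega_p\,\E|X_p|^2$. For $\omega_q<2\omega_p$ we bound the two terms separately. With \eqref{eq:N2}, we find
\begin{equation*}
   \big(\E|\mathcal{K}_p-\kappa_\nu X_p|^2\big)^{1/2}\leq C\big(\E|X_p|^2\big)^{1/2}\int_q\omega_q^{-2}\min(1,\omega_p/\omega_q)^{1/2}\leq C\omega_p^\epsilon\big(\E|X_p|^2\big)^{1/2}.
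\end{equation*}
So this part of $\Xi_\nu$ has density at most $C\omega_p^{-1+2\epsilon}$.

\paragraph{The fields $XY$ and $XY^2$.}
Let $\Gamma(x)$ be the contraction of $X(x)$ with $Y(x)$. Since $\beta_3(p_1,p_2,-q)\leq(\omega_{p_1}\omega_{p_2})^{-1/2+\epsilon}\omega_q^{-2\epsilon}$, its kernel is at most
\begin{equation*}
   C\int_q\omega_q^{-1}\,\omega_{p_1+p_2-q}^{-1}\,\beta_3(p_1,p_2,-q)\leq C(\omega_{p_1}\omega_{p_2})^{-1/2+\epsilon}.
\end{equation*}
Hence $\Gamma$ has order $\frac1{10}$. Contraction with $X(x)$ is a derivation on Gaussian polynomials, so
\begin{equation*}
   XY=X\diamond Y+\Gamma,\qquad XY^2=X\diamond Y^2+2Y\Gamma.
\end{equation*}
Here $X\diamond F$ denotes the sum of the uncontracted products of $X$ with the chaos components $F'$ of $F$. For $F=Y$ and $F=Y^2$, each component has $\int_pS_{F'}\leq\E F^2\leq C$. The density of $X\diamond F'$ is at most $C$ times the convolution of $\omega^{-1}$ with $S_{F'}$. Since \eqref{eq:average} is uniform in $k$, it follows that $X\diamond Y$ and $\Upsilon=X\diamond Y^2$ have order $\frac12$. This completes the proof of Lemma~\ref{lem:gauss}.

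\begin{thebibliography}{FLPW16}

\bibitem[BCF13]{BCF} H.~Bostelmann, D.~Cadamuro, C.~J. Fewster. Quantum energy inequality for the massive Ising model. \emph{Phys. Rev. D} 88, 025019 (2013).

\bibitem[BCM24]{BCM} H.~Bostelmann, D.~Cadamuro, J.~Mandrysch. Quantum energy inequalities in integrable models with several particle species and bound states. \emph{Ann. Henri Poincar\'e} 25 (2024).

\bibitem[BCS25]{BCS} H.~Bostelmann, D.~Cadamuro, L.~Sangaletti. Quantum $L^p$ inequalities in thermal states. arXiv preprint, November 2025.

\bibitem[BF09]{BostelmannFewster} H.~Bostelmann, C.~J. Fewster. Quantum inequalities from operator product expansions. \emph{Commun. Math. Phys.} 292, 761 (2009).

\bibitem[BG20]{BarashkovGubinelli} N.~Barashkov, M.~Gubinelli. A variational method for $\Phi^4_3$. \emph{Duke Math. J.} 169, 3339 (2020).

\bibitem[BG25]{BarashkovGunaratnam} N.~Barashkov, T.~S. Gunaratnam. The Markov property for $\varphi^4_3$ on the cylinder. arXiv:2506.21466.

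\bibitem[CF20]{CeyhanFaulkner} F.~Ceyhan, T.~Faulkner. Recovering the QNEC from the ANEC. \emph{Commun. Math. Phys.} 377, 999 (2020).

\bibitem[EGJ65]{EGJ} H.~Epstein, V.~Glaser, A.~Jaffe. Nonpositivity of the energy density in quantized field theories. \emph{Nuovo Cimento} 36, 1016 (1965).

\bibitem[FC22]{FroebCadamuro} M.~B. Fr\"ob, D.~Cadamuro. A quantum energy inequality in the Sine--Gordon model. arXiv:2212.07377.

\bibitem[Few12]{Fewster} C.~J. Fewster. Lectures on quantum energy inequalities. arXiv:1208.5399.

\bibitem[FFKP24]{FFKP} J.~R. Fliss, B.~Freivogel, E.-A. Kontou, D.~Pardo Santos. How negative can null energy be in large $N$ CFTs? arXiv:2412.10618.

\bibitem[FH05]{FewsterHollands} C.~J. Fewster, S.~Hollands. Quantum energy inequalities in two-dimensional conformal field theory. \emph{Rev. Math. Phys.} 17, 577 (2005).

\bibitem[FHR02]{FHR} L.~H. Ford, A.~D. Helfer, T.~A. Roman. Spatially averaged quantum inequalities do not exist in four-dimensional spacetime. \emph{Phys. Rev. D} 66, 124012 (2002).

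\bibitem[FILS78]{FILS} J.~Fr\"ohlich, R.~Israel, E.~H. Lieb, B.~Simon. Phase transitions and reflection positivity.~I. \emph{Commun. Math. Phys.} 62, 1 (1978).

\bibitem[Fli26]{Fliss} J.~R. Fliss. Modave lectures on energy conditions in quantum field theory and semi-classical gravity. arXiv:2605.18964.

\bibitem[FLPW16]{FLPW} T.~Faulkner, R.~G. Leigh, O.~Parrikar, H.~Wang. Modular Hamiltonians for deformed half-spaces and the averaged null energy condition. \emph{JHEP} 09, 038 (2016).

\bibitem[FO08]{FewsterOsterbrink} C.~J. Fewster, L.~W. Osterbrink. Quantum energy inequalities for the non-minimally coupled scalar field. \emph{J. Phys. A} 41, 025402 (2008).

\bibitem[FR25]{FlissRolph} J.~R. Fliss, A.~Rolph. Curious QNEIs from QNEC: new bounds on null energy in quantum field theory. arXiv:2510.26247.

\bibitem[GJ73]{GlimmJaffe} J.~Glimm, A.~Jaffe. Positivity of the $\phi^4_3$ Hamiltonian. \emph{Fortschr. Phys.} 21, 327 (1973).

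\bibitem[HLM26]{HLM} S.~Hollands, R.~Longo, G.~Morsella. A quantum dominant energy condition. arXiv:2608.01814.

\bibitem[Hol77]{Holland} C.~J. Holland. A new energy characterization of the smallest eigenvalue of the Schr\"odinger equation. \emph{Comm. Pure Appl. Math.} 30, 755 (1977).

\bibitem[HS22]{HairerSteele} M.~Hairer, R.~Steele. The $\Phi^4_3$ measure has sub-Gaussian tails. \emph{J. Stat. Phys.} 186, 38 (2022).

\bibitem[Jan97]{Janson} S.~Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.

\bibitem[JP21]{JagannathPerkowski} A.~Jagannath, N.~Perkowski. A simple construction of the dynamical $\Phi^4_3$ model. arXiv:2108.13335.

\bibitem[KLS88]{KLS} T.~Kennedy, E.~H. Lieb, B.~S. Shastry. Existence of N\'eel order in some spin-1/2 Heisenberg antiferromagnets. \emph{J. Stat. Phys.} 53, 1019 (1988).

\bibitem[MW20]{MoinatWeber} A.~Moinat, H.~Weber. Space-time localisation for the dynamic $\Phi^4_3$ model. \emph{Comm. Pure Appl. Math.} 73, 2519 (2020).

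\bibitem[Nel66]{Nelson} E.~Nelson. Derivation of the Schr\"odinger equation from Newtonian mechanics. \emph{Phys. Rev.} 150, 1079 (1966).

\bibitem[OG03]{OlumGraham} K.~D. Olum, N.~Graham. Static negative energies near a domain wall. \emph{Phys. Lett. B} 554, 175 (2003).

\end{thebibliography}

\end{document}
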